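\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Span}{span}
\title{Infinitely generated Veech groups in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

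\begin{abstract}
The infinitely generated Veech groups found by McMullen and by Hubert and Schmidt have quadratic trace fields. We prove that every totally real number field other than $\Q$ is the trace field of an infinitely generated Veech group of a closed translation surface. Surfaces with an infinitely generated Veech group are dense in every stratum of genus at least two with a marked point. We also construct infinitely generated Veech groups whose trace fields have any given number of complex places.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Veech group $\Gamma(X)$ of a translation surface $X$ consists of the derivatives of its affine automorphisms. For surfaces of infinite area defined by meromorphic differentials, Tahar \cite{Ta} classified these groups, and the discrete ones are finite or cyclic. For holomorphic differentials on closed surfaces, it is not known which Fuchsian groups occur \cite{HMSZ}. They can be much larger: McMullen \cite{Mc1} and Hubert and Schmidt \cite{HS} found examples that are not finitely generated.

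Both constructions produce a dense set of parabolic directions, using periodicity properties of surfaces whose trace field is quadratic. These properties already fail for the double regular heptagon, whose trace field is cubic \cite{Bo1}. Boulanger \cite{Bo2} records the existence of infinitely generated Veech groups in degree three or more as open.

Still less is known when the trace field is not totally real. The Veech group then has no parabolic element \cite{HL}, so the construction of Thurston and Veech \cite{Th,Ve} does not apply. The only nonelementary examples of this kind that we know in the literature come from the Arnoux--Yoccoz surface of genus three \cite{HLM}.

We obtain infinitely generated Veech groups in all degrees, with or without complex places. Our argument does not use periodic directions. It starts from two affine automorphisms whose Galois conjugates are all close to the identity, and it does not require knowing the whole Veech group of any surface.

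Throughout, a \textit{translation surface} is a compact connected Riemann surface with a nonzero holomorphic $1$-form, and Veech groups are subgroups of $SL(2,\R)$. The \textit{trace field} is the subfield of $\R$ generated by the traces of the elements of $\Gamma(X)$. For a finite set $P\subset X$, the group $\Gamma(X,P)$ consists of the derivatives of the affine automorphisms that preserve $P$. \textit{Infinitely generated} means not finitely generated.

\section{Statement of main results}

Our main theorem determines the trace fields of infinitely generated Veech groups with parabolic elements.

\begin{thm}\label{main}
Let $K\subset\R$ be a totally real number field other than $\Q$. There are translation surfaces $Y_1$ and $Y_2$, without marked points, such that:
\begin{itemize}
\item[-] $\Gamma(Y_1)$ and $\Gamma(Y_2)$ are infinitely generated and have trace field $K$;
\item[-] $\Gamma(Y_1)$ contains a parabolic element and $\Gamma(Y_2)$ contains none.
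\end{itemize}
Conversely, if an infinitely generated Veech group contains a parabolic element, then its trace field is totally real and different from $\Q$.
\end{thm}

The converse part follows from known results. The existence part, proved in Section 5, relies on a general criterion.

Suppose that $\Gamma(X)$ is nonelementary and has trace field $K$. After a linear change of coordinates, the periods of $X$ span $K^2$ over $\Q$, and $\Gamma(X)\subset SL(2,K)$. A point of $X$ is \textit{rational} if its position relative to a zero lies in $K^2$. Write $K\otimes_\Q\R=\R\times K'$, where the first factor corresponds to the given inclusion $K\subset\R$ and $K'$ is the product of the other Archimedean completions. We say that $X$ \textit{has indiscrete conjugates} if $\Gamma(X)$ is nonelementary, $K\neq\Q$, and the image of $\Gamma(X)$ in $SL(2,K')$ is not discrete.

\begin{thm}\label{criterion}
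Let $X$ be a translation surface with indiscrete conjugates.
\begin{itemize}
\item[(i)] For every finite set $P$ of rational points, $\Gamma(X,P)$ has the same limit set as $\Gamma(X)$. Either it has finite index in $\Gamma(X)$ or it is infinitely generated.
\item[(ii)] The rational points $p$ such that $\Gamma(X,\{p\})$ is infinitely generated are dense in $X$.
\end{itemize}
\end{thm}

Section 4 contains the proof.

When $\Gamma(X)$ is a lattice, that is, when $X$ is a \textit{Veech surface}, the criterion can be checked with Lyapunov exponents. Each embedding $\sigma$ of $K$ gives a rank two summand of the Kontsevich--Zorich cocycle. We denote its nonnegative exponent by $\lambda_\sigma$, with the normalization $\lambda_{\mathrm{id}}=1$.

\begin{thm}\label{veech}
Let $X$ be a Veech surface with trace field $K\neq\Q$ such that $\sum_{\sigma\neq \mathrm{id}}\lambda_\sigma<1$. This holds whenever $K$ is quadratic, and for the double regular heptagon. Then $X$ has indiscrete conjugates, and the Veech group of every branched cover of $X$ is of one of the following types:
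\begin{itemize}
\item[-] finite;
\item[-] virtually cyclic with a parabolic element;
\item[-] a lattice;
\item[-] infinitely generated, with limit set the whole circle.
\end{itemize}
\end{thm}

We prove this in Section 6. It excludes a natural way of looking for a Veech group generated by a single hyperbolic element, which is one of the problems of \cite{HMSZ}. On these surfaces, branching over periodic points of a pseudo-Anosov map never produces such a group, however many points are used.

The last two theorems, proved in Section 7, show that surfaces with indiscrete conjugates are abundant.

\begin{thm}\label{dense}
In every stratum $\mathcal H(k_1,\dots,k_n)$ of genus $g\geq2$, the surfaces with indiscrete conjugates and trace field of degree $g$ are dense. Hence the marked surfaces whose Veech group is infinitely generated, with trace field of degree $g$, are dense in $\mathcal H(k_1,\dots,k_n,0)$.
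\end{thm}

\begin{thm}\label{complex}
Let $g\geq3$ with $g\not\equiv2 \pmod 3$, and let $s$ be an integer with $1\leq s\leq g/3$. There is a surface $X\in\mathcal H(2g-2)$ with indiscrete conjugates whose trace field has degree $g$ and exactly $s$ complex places. Its Veech group is nonelementary and has no parabolic element. Some double cover of $X$ has an infinitely generated Veech group with the same trace field.
\end{thm}

All our infinitely generated groups come from marked points or branched covers. Outside Theorem \ref{veech} we do not determine their limit sets. The existence of cyclic hyperbolic Veech groups, and of nonelementary Veech groups of the second kind, is not settled here.

The remaining sections are organized as follows:
\begin{itemize}
\item[-] Section 3 collects known facts about trace fields, covers, discrete groups and periodic directions.
\item[-] Section 4 studies stabilizers of rational points.
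\item[-] Section 5 realizes all totally real fields.
\item[-] Section 6 treats covers of Veech surfaces.
\item[-] Section 7 constructs affine automorphisms whose Galois conjugates are approximately prescribed.
\end{itemize}

\section{Definitions and tools}

\subsection{Affine groups and trace fields}

Let $\Sigma$ be the set of zeros of $X$, and let $\Aff(X)$ be its group of orientation-preserving affine automorphisms. The derivative $D:\Aff(X)\to\Gamma(X)$ has finite kernel, and $\Gamma(X)$ is discrete and not cocompact. If $D\phi$ is parabolic, then $X$ decomposes into cylinders in its fixed direction, and a power of $\phi$ is an affine multitwist that fixes their boundaries pointwise \cite{Ve}.

\begin{thm}\label{known}
Suppose that $X$ has genus $g$ and that $\Gamma(X)$ contains a hyperbolic element $\gamma$.
\begin{itemize}
\item[(i)] The trace field is $K=\Q(\tr\gamma)$, and its degree is at most $g$. The absolute periods and the relative periods span the same $\Q$-subspace of $\R^2$, which is a $K$-vector space of dimension two \cite{KS,Mc1}.
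\item[(ii)] If $K=\Q$, then $\Gamma(X)$ is a lattice \cite{GJ,Mc1}.
\item[(iii)] If $\Gamma(X)$ also contains a parabolic element, then $K$ is totally real \cite{HL}.
\end{itemize}
\end{thm}

In particular, every nonelementary subgroup of $\Gamma(X)$ has trace field $K$.

Assume that $d=[K:\Q]\geq2$, and choose coordinates in which the periods span $K^2$. A prime denotes the image under $K\to K'$, and we write $\phi'=(D\phi)'$ for $\phi\in\Aff(X)$. The group $M\subset K^2$ of relative periods is a lattice in $\R^2\times K'^2$. It is commensurable with the square of the ring of integers of $K$, so it is dense in $\R^2$.

Integrating the $1$-form from a zero to a point $p$ defines $\pos(p)\in\R^2/M$. We have
\[
\pos(\phi p)=D\phi\cdot\pos(p)\qquad(\phi\in\Aff(X)).
\]
The point $p$ is rational if and only if it belongs to one of the $\Aff(X)$-invariant sets
\[
X[N]=\{p\in X: N\pos(p)=0\},\qquad N\geq1 .
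\]
If $D\phi$ is hyperbolic, then $D\phi-1$ is invertible over $K$, so every periodic point of $\phi$ is rational.

\subsection{Covers}

A translation surface is \textit{primitive} if it is not a branched translation cover of a surface of lower genus. Every translation surface $Y$ covers a primitive surface $X$. If $X$ has genus at least two, this cover is unique and every affine automorphism of $Y$ descends to $X$, see \cite{Mo,Mc2}. The genus condition holds when the trace field of $Y$ is not $\Q$.

\begin{lem}\label{cover}
Let $X$ be primitive of genus at least two. Let $Y\to X$ be a translation cover, and let $P$ be its set of branch points outside $\Sigma$. Then $\Gamma(Y)$ is a subgroup of finite index of $\Gamma(X,P)$. Every nonempty finite set $P\subset X\setminus\Sigma$ arises in this way from a double cover.
\end{lem}

\begin{proof}
Affine automorphisms of $Y$ descend to $X$ and preserve $P$. Conversely, $X\setminus(\Sigma\cup P)$ has finitely many covers of a given degree, so a subgroup of finite index of the stabilizer of $P$ lifts to $Y$. For the last assertion, branch over $P$ if its cardinality is even, and over $P$ and one zero otherwise.
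\end{proof}

\subsection{Discrete groups}

We use two classical facts. The first holds because the convex core of a nonelementary finitely generated Fuchsian group has finite positive area.

\begin{lem}[\cite{Gr}]\label{greenberg}
Let $\Delta$ be a nonelementary finitely generated subgroup of a Fuchsian group $\Gamma$. If $\Delta$ and $\Gamma$ have the same limit set, then $\Delta$ has finite index in $\Gamma$.
\end{lem}

\begin{lem}[Zassenhaus, see \cite{Ra}]\label{zass}
Every Lie group has an open neighborhood $\Omega$ of the identity such that each discrete subgroup generated by elements of $\Omega$ is nilpotent.
\end{lem}

\subsection{Period coordinates and periodic directions}

Fix a topological model $(S,\Sigma)$ for a stratum, and put $H=H^1(S,\Sigma;\R)$. Translation structures on $(S,\Sigma)$ in this stratum, up to isotopy, form a Hausdorff manifold $\widetilde{\mathcal H}$. The classes of the real and imaginary parts of the $1$-form define a local homeomorphism $\widetilde{\mathcal H}\to H\times H$. It is equivariant for the commuting actions of $GL^+(2,\R)$ and of the mapping class group. A mapping class is represented by an affine automorphism of $X\in\widetilde{\mathcal H}$ if and only if it preserves the $GL^+(2,\R)$-orbit of $X$.

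\begin{thm}\label{periodic}
Each of the following sets is dense in every stratum of genus $g$:
\begin{itemize}
\item[(i)] surfaces made of a single horizontal cylinder \cite{KZ,DGZZ};
\item[(ii)] surfaces made of horizontal cylinders whose core curves span a subspace of dimension $g$ in homology \cite[Lemma 4.4]{Fo}.
\end{itemize}
\end{thm}

\section{Stabilizers of rational points}

In this section $X$ has indiscrete conjugates, and $d$ is the degree of its trace field. We fix a norm on $K'^2$ and use the associated operator norm.

The first lemma says that the action on rational points is, up to a bounded error, the Galois conjugate linear action. The function $F$ is related to the Galois flux of \cite{Mc1} and to the heights used in \cite{Mc3}.

\begin{lem}\label{F}
There is a function $F$ from the rational points of $X$ to $K'^2$ with the following properties.
\begin{itemize}
\item[(i)] For every $\phi\in\Aff(X)$, the number $\nu(\phi)=\sup_p|F(\phi p)-\phi'F(p)|$ is finite.
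\item[(ii)] For fixed $N$ and for $R\geq1$, there are $O(R^{2d-2})$ points $p\in X[N]$ with $|F(p)|\leq R$.
\item[(iii)] The graph of $F$ is dense in $X\times K'^2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\widetilde X$ be the universal cover of $X$. Let $\dev:\widetilde X\to\R^2$ be the primitive of the $1$-form that vanishes at a chosen lift of a zero. For each deck transformation $c$ we have $\dev(cz)=\dev(z)+\pi(c)$, where $\pi(c)\in M$ is the period of $c$. A partition of unity gives a continuous map $h:\widetilde X\to K'^2$ such that $h(cz)=h(z)+\pi(c)'$. If $p$ is rational and $z$ is a lift of $p$, we set
\[
F(p)=\dev(z)'-h(z).
\]
This does not depend on the lift.

Let $\tilde\phi$ be a lift of $\phi$. Then $\dev\circ\tilde\phi=D\phi\cdot\dev+m$ for some $m\in M$, so
\[
F(\phi p)-\phi'F(p)=m'+\phi'h(z)-h(\tilde\phi z).
\]
The right-hand side is defined and continuous on all of $\widetilde X$. It is invariant under deck transformations, since $\pi(\tilde\phi c\tilde\phi^{-1})=D\phi\cdot\pi(c)$. It is therefore bounded, which proves (i).

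Triangulate $X$ by saddle connections and choose a lift of each triangle. On each lift, $\dev$ is injective and both $\dev$ and $h$ are bounded. A point counted in (ii) is thus determined by a triangle and by a vector $w=\dev(z)\in N^{-1}M$ with $|w|=O(1)$ and $|w'|\leq R+O(1)$. Since $N^{-1}M$ is a lattice in $\R^2\times K'^2$, we get (ii). Property (iii) follows from the continuity of $h$ and the density of $K^2$ in $\R^2\times K'^2$.
\end{proof}

By definition of $\nu$, we have
\begin{equation}\label{nu}
\nu(\phi\psi)\leq\nu(\phi)+\|\phi'\|\,\nu(\psi).
\end{equation}

Let $A\subset\Aff(X)$ be the kernel of the action on $H_1(X;\Z/3\Z)$. It has finite index and no torsion, so it embeds in $PSL(2,\R)$ as a torsion-free Fuchsian group that is not cocompact. Hence $A$ is a free group. It is nonabelian, and its image in $SL(2,K')$ is not discrete.

We now produce many automorphisms for which $\nu$ is small. Iterated commutators are used in a similar way by Carri\`ere \cite{Ca} to study the growth of Riemannian foliations.

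\begin{prop}\label{pigeon}
There is a nonabelian finitely generated subgroup $\Delta$ of infinite index in $A$ such that every finite set of rational points is fixed pointwise by a nontrivial element of $\Delta$.
\end{prop}

\begin{proof}
Put $\delta=1/20$. Fix two elements $g_1,g_2\in A$ that do not commute, and take $u_0\in A\setminus\{1\}$ with $u_0'$ very close to the identity. Maximal cyclic subgroups of a free group are malnormal, so one of the conjugates $g_iu_0g_i^{-1}$ does not commute with $u_0$. Call it $v_0$. We may assume that $\|\phi'-1\|\leq\delta$ for $\phi\in\{u_0^{\pm1},v_0^{\pm1}\}$. Define
\[
u_{j+1}=u_jv_ju_j^{-1}v_j^{-1},\qquad v_{j+1}=u_j^{-1}v_ju_jv_j^{-1}.
\]
Two noncommuting elements of a free group freely generate a free group. By induction, this applies to each pair $u_j,v_j$. We take $\Delta=\langle u_1,v_1\rangle$. It lies in the commutator subgroup of $\langle u_0,v_0\rangle$, so it has infinite index in $A$.

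Suppose that two matrices $\alpha,\beta$ and their inverses are within $\epsilon\leq\delta$ of the identity. Then
\[
\|\alpha\beta\alpha^{-1}\beta^{-1}-1\|=\|(\alpha\beta-\beta\alpha)\alpha^{-1}\beta^{-1}\|\leq2\epsilon^2(1+\epsilon)^2\leq\epsilon/2 .
\]
Together with \eqref{nu} and the inequality $\sum_{i=0}^3(1+\delta)^i\leq5$, this gives a constant $C$ such that
\[
\|\phi'-1\|\leq2^{-j}\delta\quad\text{and}\quad\nu(\phi)\leq 5^jC\qquad\text{for }\phi\in\{u_j^{\pm1},v_j^{\pm1}\}.
\]

For $j\geq1$, let $W_j\subset\Delta$ be the set of positive words of length $2^j$ in $u_j$ and $v_j$. It has $2^{2^j}$ elements. Every prefix $\phi$ of such a word satisfies $\|\phi'\|\leq(1+2^{-j}\delta)^{2^j}\leq2$. By \eqref{nu}, every $w\in W_j$ has $\nu(w)\leq2\cdot10^jC$.

Let $p_1,\dots,p_k\in X[N]$. For $w\in W_j$ we have
\[
|F(wp_i)|\leq2|F(p_i)|+2\cdot10^jC .
\]
By Lemma \ref{F}(ii), the tuple $(wp_1,\dots,wp_k)$ takes $O(10^{jk(2d-2)})$ values. For large $j$ this is less than $2^{2^j}$. Two distinct words $w_1,w_2$ then give the same tuple, and $w_1^{-1}w_2$ fixes every $p_i$.
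\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\Lambda$ be the limit set of $\Gamma(X)$, which is also that of $A$. By Lemma \ref{greenberg}, the limit set $\Lambda_\Delta$ of $\Delta$ is a proper closed subset of $\Lambda$.

Let $I$ be an open arc that meets $\Lambda$. Pairs of fixed points of hyperbolic elements of $A$ are dense in $\Lambda\times\Lambda$. So some $\gamma\in A$ has its attracting point in $I$ and its repelling point outside $\Lambda_\Delta$. After replacing $\gamma$ by a power, we have $\gamma\Lambda_\Delta\subset I$. Proposition \ref{pigeon} gives a nontrivial $\phi\in\Delta$ that fixes $\gamma^{-1}P$ pointwise. Then $\gamma\phi\gamma^{-1}$ fixes $P$ pointwise and has infinite order, and its fixed points on the circle lie in $I$. Hence the limit set of $\Gamma(X,P)$ meets $I$. As $I$ was arbitrary, this limit set is $\Lambda$. The rest of (i) is Lemma \ref{greenberg}.

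For (ii), let $\sigma:K\to\C$ be an embedding other than the inclusion. We claim that $\sigma(D\phi)$ has an eigenvalue $\mu$ with $|\mu|>1$ for some $\phi\in\Aff(X)$. Otherwise $\sigma$ maps all traces into $[-2,2]$. Then $\sigma$ is real, and $\sigma(\Gamma(X))$ is a subgroup of $SL(2,\R)$ without hyperbolic elements. Such a group is solvable, whereas $\Gamma(X)$ contains a nonabelian free group. This proves the claim.

Choose a nonzero $\R$-linear map $\ell:K'^2\to\C$ with $\ell\circ\phi'=\mu\ell$. By Lemma \ref{F}(i), there is a constant $C$ such that
\[
|\ell F(\phi p)|\geq|\mu|\,|\ell F(p)|-C
\]
for all rational $p$. If $|\ell F(p)|>C/(|\mu|-1)$, then $|\ell F(\phi^np)|$ increases strictly with $n$, so the orbit of $p$ is infinite. For such a point, $\Gamma(X,\{p\})$ has infinite index in $\Gamma(X)$, and it is infinitely generated by (i). These points are dense by Lemma \ref{F}(iii).
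\end{proof}

\section{Totally real trace fields}

Pankau \cite{Pa} showed that the construction of Thurston and Veech realizes every totally real field. We need examples in which the conjugates of both twists are close to the identity. Here is a direct construction.

\begin{prop}\label{TV}
Let $K\subset\R$ be a totally real number field other than $\Q$. There is a primitive translation surface with trace field $K$ and indiscrete conjugates, whose periods span $K^2$ and whose horizontal and vertical directions are fixed by parabolic elements.
\end{prop}

\begin{proof}
The quadratic form $\Tr(x^2)$ on $K$ is rational and positive definite. Every positive rational number is a sum of rational squares, so this form is a sum of squares of rational linear forms. Thus there are nonzero $w_1,\dots,w_m\in K$ with $\Tr(x^2)=\sum_j\Tr(w_jx)^2$. Changing signs, we may assume that $w_j>0$. Polarization gives
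\begin{equation}\label{frame}
x=\sum_j\Tr(w_jx)\,w_j\qquad(x\in K).
\end{equation}

By Minkowski's theorem, $K$ contains an algebraic integer $\alpha>1$ whose images under all other embeddings have modulus less than one. Let $q\geq1$ be an integer such that all $qw_iw_j$ are algebraic integers. Put
\[
\beta=q\alpha^n,\qquad N_{ij}=\Tr(\beta w_iw_j)\in\Z .
\]
As $n\to\infty$ we have $\beta\to\infty$ and $\beta'\to0$. For large $n$, the symmetric matrix $(N_{ij})$ therefore has positive entries. By \eqref{frame}, $\sum_jN_{ij}w_j=\beta w_i$.

Take $N_{ij}$ rectangles of height $w_i$ and width $w_j$, labelled $(i,j)$. For each $i$, glue the rectangles with first label $i$ cyclically along their vertical sides. For each $j$, glue those with second label $j$ cyclically along their horizontal sides. We obtain a connected translation surface with periods in $K^2$. The circumference of each of these horizontal and vertical cylinders is $\beta$ times its transverse size. So the Veech group contains
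\[
u=\begin{pmatrix}1&\beta\\0&1\end{pmatrix},\qquad v=\begin{pmatrix}1&0\\\beta&1\end{pmatrix}.
\]

By Theorem \ref{known}, the trace field is $\Q(\tr uv)=\Q(\beta^2)$. It equals $K$, because $\beta^2$ is larger than its images under all other embeddings of $K$. The group $\langle u,v\rangle$ is nonelementary. For large $n$, the matrices $u'$ and $v'$ lie in the neighborhood given by Lemma \ref{zass} for $SL(2,K')$, so they generate a group that is not discrete. Finally, pass to the primitive quotient. Its Veech group still contains $u$ and $v$, and its periods still span $K^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be given by Proposition \ref{TV}, and let $d=[K:\Q]$. Consider a point at distance $h$ from a boundary of a cylinder of height $h_0$. It has a finite orbit under an affine twist of that cylinder if and only if $h/h_0\in\Q$.

Since $K\neq\Q$, there is a rational point $p$ on a horizontal saddle connection for which this ratio, in the vertical cylinder containing $p$, is irrational. The horizontal multitwist fixes $p$, while the orbit of $p$ under the vertical multitwist is infinite. So $\Gamma(X,\{p\})$ contains a parabolic element and has infinite index in $\Gamma(X)$. It is infinitely generated by Theorem \ref{criterion}. Lemma \ref{cover} gives a double cover $Y_1$ whose Veech group has finite index in it. This Veech group is infinitely generated, contains a parabolic element and has trace field $K$.

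We turn to $Y_2$. Let $b$ bound the number of maximal cylinders of $X$ in any one direction, and let $\ell>b$ be a prime. Since $M$ is dense in $\R^2$, there is a finite set $P\subset X[\ell]\setminus\Sigma$ that $\pos$ maps onto $\ell^{-1}M/M$. We claim that $\Gamma(X,P)$ has no parabolic element.

Otherwise, some direction decomposes $X$ into at most $b$ cylinders, and all points of $P$ have rational relative heights in them. This direction is defined over $K$. Let $y:K^2\to K$ be a nonzero $K$-linear form vanishing on it. The group $L=y(M)$ is free abelian of rank $d$. It contains the heights $h_j$ of the cylinders, measured with $y$. For each $p\in P$, the class $y(\pos(p))\in\ell^{-1}L/L$ lies in the image of $\Q h_j\cap\ell^{-1}L$ for some $j$, and this image has $\ell$ elements. By the choice of $P$, these classes fill $\ell^{-1}L/L$. Hence $\ell^d\leq b\ell$, which contradicts $d\geq2$ and $\ell>b$.

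Since $\Gamma(X)$ has parabolic elements, $\Gamma(X,P)$ has infinite index in it. It is infinitely generated by Theorem \ref{criterion}, and Lemma \ref{cover} provides $Y_2$.

For the converse, an infinitely generated Fuchsian group contains a hyperbolic element and is not a lattice. Apply parts (ii) and (iii) of Theorem \ref{known}.
\end{proof}

\section{Covers of Veech surfaces}

\begin{proof}[Proof of Theorem \ref{veech}]
Every exponent $\lambda_\sigma$ with $\sigma\neq\mathrm{id}$ is less than one \cite{Fo}, so the hypothesis holds when $K$ is quadratic. For the double heptagon, the exponents are $1$, $3/5$ and $1/5$, see \cite{BM}.

Assume now that $\sum_{\sigma\neq\mathrm{id}}(\lambda_\sigma+\epsilon)<1$ for some $\epsilon>0$. The field $K$ is totally real, so $SL(2,K')=\prod_{\sigma\neq\mathrm{id}}SL(2,\R)$. Write $G=SL(2,\R)$, $\Gamma=\Gamma(X)$ and $g_t=\operatorname{diag}(e^t,e^{-t})$. Normalize the Haar measure so that $\Gamma\backslash G$ has volume one. Let $B$ be a bounded subset of a fundamental domain, of measure $3/4$.

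For every $t$, the points $x\in B$ such that $xg_t\in\gamma B$ for some $\gamma\in\Gamma$ form a set of measure at least $1/2$. By Oseledets' theorem, for large $t$ and on a subset of measure at least $1/4$, the element $\gamma$ satisfies
\begin{equation}\label{lyap}
\|\sigma(\gamma)\|\leq e^{(\lambda_\sigma+\epsilon)t}\qquad\text{for all }\sigma\neq\mathrm{id}.
\end{equation}
If $x_1$ and $x_2$ give the same $\gamma$, then $h=x_1^{-1}x_2$ and $g_{-t}hg_t$ both lie in the bounded set $B^{-1}B$. The lower left entry of $h$ is then $O(e^{-2t})$. So each $\gamma$ accounts for a set of measure $O(e^{-2t})$. It follows that at least $ce^{2t}$ elements of $\Gamma$ satisfy \eqref{lyap}, for some $c>0$.

The matrices of norm at most $R$ in $SL(2,\R)$ form a set of volume $O(R^2)$. A discrete subgroup of $SL(2,K')$ therefore has only
\[
O\Bigl(\prod_{\sigma\neq\mathrm{id}}e^{2(\lambda_\sigma+\epsilon)t}\Bigr)=o(e^{2t})
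\]
elements within the bounds \eqref{lyap}. Hence $X$ has indiscrete conjugates.

The primitive quotient $X_0$ of $X$ is also a Veech surface with indiscrete conjugates. Let $Y$ cover $X$. By Lemma \ref{cover}, $\Gamma(Y)$ has finite index in $\Gamma(X_0,P)$ for some finite set $P$. If $\Gamma(Y)$ has no hyperbolic element, it is of one of the first two types. Otherwise the points of $P$ are rational, and Theorem \ref{criterion} shows that $\Gamma(Y)$ is of one of the last two types.
\end{proof}

\begin{ex}
Let $X$ be the double regular heptagon. The centers of the two heptagons are fixed by a rotation of order seven, so they are rational. They are not Weierstrass points, so their orbits under $\Aff(X)$ are infinite \cite{ASZ}. The double cover branched over them has genus six. Its Veech group is infinitely generated, has the whole circle as limit set, and has trace field $\Q(\cos(\pi/7))$. The method of \cite{HS} does not apply here, because the centers are not connection points \cite{Bo1}.
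\end{ex}

\section{Veech groups with prescribed Galois conjugates}

We start from a surface with one affine automorphism $a$, parabolic or of order three. We perturb the surface so that $a$ stays affine and a conjugate of $a$ becomes affine as well. The conjugating map is a product of high powers of Dehn twists. The convergence of such products to compositions of projections was exploited by Strenner \cite{St} in his study of stretch factors. Trace fields of prescribed degree in every stratum were constructed by Lanneau and Liechti \cite{LL}.

\subsection{Admissible planes}

We use the notation of Subsection 3.4, with genus $g\geq2$. Let $\langle\cdot,\cdot\rangle$ be the intersection form on $H$. It factors through $\overline H=H^1(S;\R)$. If this form is nonzero on a plane $V\subset H$, we denote by $V^\perp\subset\overline H$ the symplectic complement of the image of $V$. Mapping classes act on $H$ and $\overline H$ by push-forward.

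Fix a surface $X_*\in\widetilde{\mathcal H}$ with periods $(x_*,y_*)$, and a triangulation of $X_*$ by saddle connections. Put $V_*=\Span(x_*,y_*)$. Consider the pairs $(x,y)\in H\times H$ that give every triangle a positive area, and let $\cU$ be the connected component of $(x_*,y_*)$ in this open set. Gluing the triangles defines a continuous map $(x,y)\mapsto X(x,y)$ from $\cU$ to $\widetilde{\mathcal H}$, where $X(x,y)$ has periods $(x,y)$. The set $\cU$ is invariant under $GL^+(2,\R)$, and the map is equivariant. For fixed $y$, the set of $x$ with $(x,y)\in\cU$ is convex.

\begin{defn}
A plane $V\subset H$ is \textit{admissible} if it has a basis in $\cU$. All its bases with $\langle x,y\rangle>0$ then belong to $\cU$, and the surfaces $X(x,y)$ form one $GL^+(2,\R)$-orbit, denoted by $\cO(V)$.

An integral class $c\in H$ is a \textit{cylinder class} if there is $x$ such that $(x,c)\in\cU$ and $X(x,c)$ is a single horizontal cylinder of height one.
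\end{defn}

Admissibility is an open condition. By Theorem \ref{periodic}(i), every nonzero vector of an admissible plane is a limit of multiples of cylinder classes.

Let $c$ be a cylinder class. The horizontal measured foliation of $X(x,c)$ does not depend on $x$, because it is determined by $c$ in each triangle. So there is a Dehn twist $T_c$, about the core curve of the cylinder, such that
\begin{equation}\label{twist}
T_cz=z+\langle z,c\rangle c\quad(z\in H),\qquad T_cX(x,c)=X(T_cx,c)\quad((x,c)\in\cU).
\end{equation}

\begin{lem}\label{step}
Let $c$ be a cylinder class, and let $B$ be a compact subset of
\[
\{x\in H:\ (x,c)\in\cU,\ \langle x,c\rangle=1\}.
\]
For all large $n$, the following holds. If $x,\hat x\in B$ and $y=c+(x-\hat x)/n$, then the planes $\Span(x,y)$ and $\Span(\hat x,y)$ are admissible, and
\[
T_c^n\,\cO(\Span(x,y))=\cO(\Span(\hat x,y)).
\]
\end{lem}

\begin{proof}
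We may replace $B$ by its convex hull. For $r\in[0,1]$, put $x_r=x+r(\hat x-x)$ and $y_r=c+(x-x_r)/n$. For large $n$, the pairs $(x,y_r)$ and $(x_r,y_r)$ belong to $\cU$. Since $\langle y_r,c\rangle=0$, we have
\[
T_c^ny_r=y_r,\qquad T_c^nx=x+nc=x_r+ny_r .
\]
So the two paths $T_c^nX(x,y_r)$ and $X(x_r+ny_r,y_r)$ in $\widetilde{\mathcal H}$ have the same periods. They coincide at $r=0$ by \eqref{twist}. As the period map is a local homeomorphism, they coincide at $r=1$.
\end{proof}

\subsection{Chains and their holonomy}

A \textit{chain} is a sequence $c_0,\dots,c_{m+1}$ in $H$ such that $E_j=\Span(c_j,c_{j+1})$ is an admissible plane for $0\leq j\leq m$. For $1\leq j\leq m$, the spaces $E_j^\perp$ and $E_{j-1}^\perp$ are both complements of the line spanned by $c_j$ in the hyperplane of $\overline H$ orthogonal to $c_j$. Let $\pi_j:E_j^\perp\to E_{j-1}^\perp$ be the projection parallel to $c_j$. The \textit{holonomy} of the chain is the symplectic map
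\[
\pi_1\circ\dots\circ\pi_m:E_m^\perp\to E_0^\perp .
\]
It depends continuously on the chain and does not change when the vectors are rescaled.

\begin{lem}\label{holonomy}
Every element of $Sp(V_*^\perp)$ is the holonomy of a chain with $E_0=E_m=V_*$.
\end{lem}

\begin{proof}
Reversing such a chain inverts its holonomy. Two such chains can be concatenated after inserting a generic vector of $V_*$ between them, and the holonomies are then composed. So the holonomies form a subgroup.

Let $e,f$ be a basis of $V_*$ with $\langle e,f\rangle=1$. Let $w\in H$ be a small vector orthogonal to $V_*$. Consider the chain
\[
e,\quad f,\quad e+f+w,\quad e,\quad f .
\]
For $z\in V_*^\perp$ and $\kappa=\langle z,w\rangle$, the three projections give, in $\overline H$,
\[
z\ \longmapsto\ z-\kappa e\ \longmapsto\ z+\kappa f+\kappa w\ \longmapsto\ z+\kappa w .
\]
The holonomy is thus the transvection $z\mapsto z+\langle z,w\rangle w$. These transvections generate $Sp(V_*^\perp)$.
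\end{proof}

When $V$ is close to $V_*$, we identify $V^\perp$ with $V_*^\perp$ by projecting along the image of $V_*$.

\begin{prop}\label{closing}
Let $a\in\Aff(X_*)$. Assume that $Da\neq\pm1$ and that $a^2-\tau a+1=0$ on $H$, for some integer $\tau$. Let $\Pi\in Sp(V_*^\perp)$. There are admissible planes $V$ arbitrarily close to $V_*$, and mapping classes $b$ conjugate to $a$, such that:
\begin{itemize}
\item[(i)] both $a$ and $b$ preserve $\cO(V)$;
\item[(ii)] the action of $b$ on $V^\perp$ is arbitrarily close to $\Pi a\Pi^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
The maps $(x,y)\mapsto aX(x,y)$ and $(x,y)\mapsto X(ax,ay)$ have the same periods and agree at $(x_*,y_*)$. So they agree near this point. Hence $a$ preserves $\cO(V)$ for every $a$-invariant plane $V$ close to $V_*$. By the quadratic relation, every plane of the form $\Span(y,ay)$ is $a$-invariant.

Take a chain with $E_0=E_m=V_*$ and holonomy $\Pi$. Since $a$ is not scalar on $V_*$, we can add two vectors of $V_*$ at each end so that
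\[
c_0=ac_1,\qquad c_{m+1}=ac_m .
\]
This does not change the holonomy. Now perturb and rescale $c_1,\dots,c_m$ so that they become cylinder classes, and keep the two relations above. The planes $E_0$ and $E_m$ are then as close to $V_*$ as we wish, and the holonomy is as close to $\Pi$ as we wish.

For a positive integer $n$, consider the following system in the unknowns $y_1,\dots,y_m\in H$, where $y_0=ay_1$ and $y_{m+1}=ay_m$:
\begin{equation}\label{system}
y_j=c_j+\frac1n\left(\frac{y_{j+1}}{\langle y_{j+1},c_j\rangle}-\frac{y_{j-1}}{\langle y_{j-1},c_j\rangle}\right),\qquad 1\leq j\leq m .
\end{equation}
The denominators do not vanish near $(c_1,\dots,c_m)$. For large $n$, the right-hand side is a contraction of a small ball around this point. So \eqref{system} has a solution, and $y_j\to c_j$ as $n\to\infty$.

Put $V_j=\Span(y_j,y_{j+1})$, so that $V_j\to E_j$. Apply Lemma \ref{step} with $x$ and $\hat x$ equal to the two fractions in \eqref{system}. For large $n$ it gives $T_{c_j}^n\cO(V_j)=\cO(V_{j-1})$. Therefore $\psi=T_{c_1}^n\cdots T_{c_m}^n$ maps $\cO(V_m)$ to $\cO(V_0)$. The planes $V_0$ and $V_m$ are $a$-invariant and close to $V_*$, so $a$ preserves both orbits. Thus (i) holds with
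\[
V=V_0,\qquad b=\psi a\psi^{-1}.
\]

The twist $T_{c_j}^n$ maps $V_j^\perp$ to $V_{j-1}^\perp$, and it moves every vector by a multiple of $c_j$. On $V_j^\perp$ it is therefore given by
\[
z\longmapsto z-\frac{\langle z,y_{j-1}\rangle}{\langle c_j,y_{j-1}\rangle}\,c_j ,
\]
which converges to $\pi_j$ as $n\to\infty$. So $\psi:V_m^\perp\to V_0^\perp$ converges to the holonomy of the chain. The actions of $a$ on $V_m^\perp$ and on $V_*^\perp$ are close to each other, and (ii) follows.
\end{proof}

\subsection{The trace field}

\begin{prop}\label{field}
In the setting of Proposition \ref{closing}, assume that $\tau\in\{2,-1\}$. Let $s\geq0$. Suppose that $V_*^\perp$ is an orthogonal direct sum of $a$-invariant symplectic subspaces of the following kinds:
\begin{itemize}
\item[-] $g-1-2s$ copies of $(\R^2,\det)$, on which $a$ acts by nonscalar elements of $SL(2,\R)$;
\item[-] $s$ copies of $(\C^2,\operatorname{Re}\det)$, on which $a$ acts by nonscalar elements of $SL(2,\C)$.
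\end{itemize}
Then $X_*$ is a limit of surfaces with indiscrete conjugates whose trace fields have degree $g$ and exactly $s$ complex places.
\end{prop}

\begin{proof}
If $\alpha,\beta\in SL(2,\C)$ have the same trace, then $(\alpha-\beta)^2$ is the scalar $\tr(\alpha\beta^{-1})-2$. For nonscalar $\alpha$, the function $\xi\mapsto\tr(\alpha\xi\alpha^{-1}\xi^{-1})-2$ is a nonconstant polynomial on $SL(2,\C)$ that vanishes at the identity. It is an open map, and it takes infinitely many values on every neighborhood of the identity in $SL(2,\R)$.

We can therefore choose a block diagonal $\Pi\in Sp(V_*^\perp)$, close to the identity, with the following properties:
\begin{itemize}
\item[-] $(a-\Pi a\Pi^{-1})^2$ has $g-1$ distinct eigenvalues on $V_*^\perp$, each of multiplicity two;
\item[-] these eigenvalues satisfy $0<|z|<1/4$, and exactly $2s$ of them are not real;
\item[-] $a\Pi a^{-1}\Pi^{-1}$ and its conjugate by $a$ lie in the neighborhood $\Omega$ given by Lemma \ref{zass} for $GL(V_*^\perp)$.
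\end{itemize}
Apply Proposition \ref{closing}, and choose $X\in\cO(V)$ close to $X_*$. Then $a$ and $b$ are affine automorphisms of $X$.

The operator $(a-b)^2$ on $\overline H$ has a characteristic polynomial $\chi\in\Z[z]$ of degree $2g$. On the image of $V$ it is the scalar $t=\tr D(ab^{-1})-2$. On $V^\perp$ it is close to $(a-\Pi a\Pi^{-1})^2$, so the other $2g-2$ roots of $\chi$ satisfy $0<|z|<1/4$. A monic irreducible factor of $\chi$ having one of these roots has a nonzero integer as constant term. It must then have a root of modulus greater than $4$, and this root can only be $t$. Hence $|t|>4$, and $\chi$ is the square of the minimal polynomial of $t$.

It follows that $u=ab^{-1}$ has hyperbolic derivative. By Theorem \ref{known}, the trace field of $X$ is $K=\Q(t)$, of degree $g$. Near each eigenvalue of $(a-\Pi a\Pi^{-1})^2$ lies exactly one conjugate of $t$. The set of conjugates is stable under complex conjugation, so this conjugate is real if and only if the eigenvalue is. Thus $K$ has exactly $s$ complex places.

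The derivative of $a$ is parabolic or of order three, so it does not preserve the axis of $Du$. Hence the derivatives of $u$ and $v=aua^{-1}$ generate a nonelementary group. Since $[K:\Q]=g$, the period map $H_1(X;\Q)\to K^2$ is an isomorphism. As a representation of $\Aff(X)$, the space $K'^2$ is therefore isomorphic to the kernel of the period map $H_1(X;\R)\to\R^2$, which is Poincar\'e dual to $V^\perp$. On $V^\perp$, the automorphisms $u$ and $v$ act by elements of $\Omega$. The group $\langle u',v'\rangle$ is isomorphic to $\langle Du,Dv\rangle$, so it is not nilpotent. By Lemma \ref{zass}, it is not discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Take a surface as in Theorem \ref{periodic}(ii), and change the heights of its cylinders slightly so that their moduli become rational. The surfaces $X_*$ obtained in this way are dense. Each has an affine horizontal multitwist $a$. It acts on $H$ as $1+N$, where
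\[
Nz=\sum_j n_j\langle z,e_j\rangle e_j .
\]
Here the $n_j$ are positive integers, and the classes $e_j$ are dual to the core curves. These curves are disjoint, so $N^2=0$ and we can take $\tau=2$.

The operator $N$ has rank $g$ on $\overline H$ and rank one on $V_*$, hence rank $g-1$ on $V_*^\perp$. Its kernel in $V_*^\perp$ is Lagrangian. Choose a Lagrangian complement of this kernel, and a basis $(z_i)$ of the complement that diagonalizes the symmetric form $\langle z,Nw\rangle$. The planes $\Span(z_i,Nz_i)$ give the decomposition required in Proposition \ref{field}, with $s=0$. This proves the first assertion. The second follows from it and from Theorem \ref{criterion}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Let $X_*$ be the curve $w^3=z^{g+1}-1$ with the form $\omega=dz/w^2$. Since $3$ does not divide $g+1$, the curve has genus $g$ and a single point at infinity, which is the only zero of $\omega$. The map $a(z,w)=(z,e^{2\pi i/3}w)$ is affine, and its derivative has order three. There is only one zero, so $H=\overline H$. The quotient by $a$ is a sphere, so $a^2+a+1=0$ on $H$ and we can take $\tau=-1$.

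The space of holomorphic forms splits into two eigenspaces of $a$. One is spanned by the forms $z^jdz/w$ with $0\leq j\leq(g-3)/3$, and has dimension $q=\lfloor g/3\rfloor$. The other has dimension $g-q$ and contains $\omega$. Choose an orthogonal basis of eigenforms that contains $\omega$, and take real and imaginary parts. This splits $V_*^\perp$ into $g-1$ orthogonal invariant planes. With respect to the symplectic orientation, $a$ rotates $q$ of them by $2\pi/3$ in one direction, and the other $g-1-q\geq q$ in the opposite direction.

The sum of two planes with opposite rotations is isomorphic to $(\C^2,\operatorname{Re}\det)$ with the action of a real rotation matrix. Indeed, $\R^2$ and $i\R^2$ are orthogonal in this space, and they carry the forms $\det$ and $-\det$. Since $s\leq q$, we can form $s$ such sums. Proposition \ref{field} then gives a surface $X\in\mathcal H(2g-2)$ with indiscrete conjugates, whose trace field has degree $g$ and exactly $s$ complex places.

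Its Veech group has no parabolic element, by Theorem \ref{known}(iii). The surface is primitive, because its absolute periods have rank $2g$. Theorem \ref{criterion}(ii) and Lemma \ref{cover} provide the double cover.
\end{proof}

\end{document}
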